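# A deterministic pivot rule with a quasi-polynomial number of pivots

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a deterministic pivot rule, computable in polynomial time per pivot, with which the simplex algorithm solves every linear program with $d$ variables and $n$ constraints in at most $2n^{\log d+1}$ pivots.

Consider the problem of maximizing $cx$ over $P=\{x\in\mathbb R^d: a_ix\le b_i,\ 1\le i\le n\}$. A *feasible basis* is a set $B$ of $d$ constraints with independent normals whose hyperplanes meet in a point $x_B$ of $P$. Write $c=\sum_{i\in B}y_ia_i$, and call $i\in B$ *improving* if $y_i<0$. A *pivot* releases an improving constraint and follows the resulting ray until it is blocked by another constraint, which joins the basis. If the ray is never blocked, the program is unbounded and we stop. A *pivot rule* chooses the constraint to release and breaks ties among the blocking ones. It may keep a record of its earlier steps. We write $\log$ for $\log_2$.

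It is a long-standing question whether a deterministic rule that takes polynomial time per step can guarantee a subexponential number of pivots.

In 1972 Klee and Minty [11] showed that Dantzig's rule can take exponentially many pivots. The same was later shown for many other deterministic rules, among them Bland's [2] and Zadeh's [4]. In 1992 Kalai [8] and Matoušek, Sharir and Welzl [14] found randomized rules with a subexponential expected number of pivots. Hansen and Zwick [6] improved them in 2015. When $n=2d$ these bounds are $\exp(O(\sqrt d))$. I know of no better published bound for a polynomial-time rule, and of no subexponential one for a deterministic rule.

Much shorter paths exist. In 1992 Kalai and Kleitman [9] bounded the diameter of the graph of $P$ by $n^{\log d+2}$, and Kalai [7] obtained a bound of the same kind for monotone paths. For later refinements see [13, 16]. Finding a shortest monotone path is NP-hard even on simple polytopes, as Black and Steiner [3] proved in 2026.

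This note answers the question as posed above. Theorem 1 gives a deterministic rule that attains the Kalai–Kleitman bound. Theorem 2 extends it to the active-set method of convex quadratic programming. Theorem 3 gives a deterministic subexponential rule that looks only at signs.

The key idea is that of [9]: a walk that has met at most half of the constraints is a walk in a problem of half the size. Ranking facets by their optimal values is the idea of [7]. The length bound is therefore not new. What is added is a procedure that produces each step in polynomial time. The observation is simple and may be known to experts, though I have not found it stated.

These results fall short of what one would most like. The rule of Theorem 1 solves auxiliary linear programs to choose its pivots, so it is not a faster way to solve linear programs. The rule of Theorem 3 uses no solver, but it consults a table for which I have only a probabilistic construction. I do not obtain an explicit subexponential rule that uses no solver, or a polynomial bound.

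**Theorem 1.** *There is a deterministic pivot rule that, from any feasible basis of any rational linear program, reaches an optimal basis or an unbounded ray in at most*
$$2n^{\log d+1}\tag{1}$$
*pivots, degenerate pivots included. The time per pivot and the memory are polynomial in the size of the program.*

*Proof.* We first remove degeneracy by the usual lexicographic perturbation. Number the constraints so that the initial basis comes last, and replace $b_i$ by $b_i+\varepsilon^i$. Here $\varepsilon>0$ is a sufficiently small rational of polynomial length. The initial basis remains feasible, and the constraints tight at any point now have independent normals. Every pivot of the new program is a legal pivot of the old one, and the multipliers $y_i$ do not depend on $b$. So we may work with the new program.

For a set $I$ of constraints, let $F_I$ be the face of $P$ on which they are all tight. For $j\notin I$ put
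$$v_I(j)=\sup\{cx:x\in F_{I\cup\{j\}}\}\in[-\infty,+\infty].$$
We use two properties of pivots.

**(A)** A pivot keeps every member of $B$ other than the released one, and it strictly increases the objective.

**(B)** If $I\subseteq B$ and no member of $B\setminus I$ is improving, then $x_B$ is optimal on $F_I$.

Property (A) holds because no constraint outside $B$ is tight at $x_B$. For (B), note that $cx=\sum y_ia_ix\le\sum y_ib_i=cx_B$ for every $x\in F_I$.

We define a recursive procedure $\mathrm{Walk}(I,N)$, where $I$ and $N$ are disjoint sets of constraints. It is called only when the current basis satisfies $I\subseteq B\subseteq I\cup N$. Its pivots are pivots of the whole program, and it never releases a member of $I$. The call is *over* as soon as

- no member of $B\setminus I$ is improving, or
- $B\not\subseteq I\cup N$.

This is tested when the call begins and after every pivot. A call that is over is abandoned at once, together with the calls it has opened. Until then it carries out the following steps.

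1. Sort $N$ by increasing $v_I$, breaking ties by index. Let $L$ consist of the first $\lfloor |N|/2\rfloor$ members and $U$ of the others.
2. If $B\cap U=\emptyset$, call $\mathrm{Walk}(I,L)$.
3. Let $j$ be the least member of $B\cap U$, and call $\mathrm{Walk}(I\cup\{j\},N\setminus\{j\})$.
4. Pivot, releasing $j$.
5. Call $\mathrm{Walk}(I,U\setminus\{j\})$.

We claim that each step can be carried out, and that the call is over after step 5 at the latest. We use induction on $|N|$. If $N=\emptyset$, then $B=I$ and the call is over at once. Otherwise every inner call has a smaller second argument, so it ends. In checking each step we may assume that the outer call is not yet over. Thus $B\subseteq I\cup N$, and some member of $B\setminus I$ is improving.

The call in step 2 can then have ended only because $B\not\subseteq I\cup L$. So $B$ meets $U$ when step 3 begins, whether or not step 2 made a call.

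The call in step 3 can have ended only because no member of $B\setminus(I\cup\{j\})$ is improving. Hence $j$ is improving and step 4 is legal. By (B), the objective equals $v_I(j)$ just before step 4.

By (A), from step 4 on every basis in the outer call contains $I$ and has value greater than $v_I(j)$. A basis containing $I\cup\{k\}$ has value at most $v_I(k)$, and $v_I(k)\le v_I(j)$ for all $k\in L\cup\{j\}$. So no member of $L\cup\{j\}$ belongs to any of these bases. For them, $B\subseteq I\cup N$ is equivalent to $B\subseteq I\cup(U\setminus\{j\})$. The call in step 5 is therefore legal, and it is over exactly when the outer call is. This proves the claim.

The rule is $\mathrm{Walk}(\emptyset,\{1,\dots,n\})$. Unless it finds an unbounded ray, it ends at an optimal basis.

Consider the work done between two pivots. A call that is not over when it begins cannot be over before the next pivot. So the calls that are opened in this period and are not over at once are nested, and there are at most $n$ of them. Each solves at most $n$ linear programs in step 1, which takes polynomial time [10]. The memory is a stack of at most $n+1$ calls.

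It remains to count the pivots. Let $H(e,m)$ be the largest number made by a call with $d-|I|=e$ and $|N|\le m$. Then $H(0,m)=H(e,0)=0$. Also $H(1,m)\le1$, since one pivot along a one-dimensional face reaches its optimum. Both $L$ and $U\setminus\{j\}$ have at most $\lfloor m/2\rfloor$ members, so
$$H(e,m)\le 2H(e,\lfloor m/2\rfloor)+H(e-1,m-1)+1.\tag{2}$$
Put $h(e,\ell)=H(e,2^{\ell+1}-1)+\frac12$. Then $h(1,\ell)\le\frac32$ and $h(e,0)\le\frac32$. For $e\ge2$ and $\ell\ge1$, (2) gives
$$h(e,\ell)\le2h(e,\ell-1)+h(e-1,\ell).$$
By induction,
$$h(e,\ell)\le\tfrac32\,2^\ell\binom{e-1+\ell}{\ell}\le\tfrac32\,(2e)^\ell .$$
Taking $e=d$ and $\ell=\lfloor\log n\rfloor$ gives (1). ∎

When the optimum is finite, the bound can be made to depend only on $r=n-d\ge1$, the number of equations in standard form. Compute an optimal basis $B^*$ of the perturbed program, put $I=B\cap B^*$, and call $\mathrm{Walk}(I,\{1,\dots,n\}\setminus I)$. The face $F_I$ contains an optimal vertex, and here $e\le r$ and $|N|\le2r$. So at most $2(2r)^{\log r+1}$ pivots are made, however many variables there are.

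Now replace $cx$ by a strictly concave quadratic function $\varphi$. Call a set $B$ of constraints with independent normals *stationary* if the maximizer $x_B$ of $\varphi$ on the intersection of their hyperplanes lies in $P$. Write $\nabla\varphi(x_B)=\sum_{i\in B}y_ia_i$, and again call $i$ improving if $y_i<0$.

A pivot of the *primal active-set method* deletes an improving constraint and moves toward the maximizer on the enlarged affine subspace. Whenever a constraint blocks the way, it is added to the set and the target is recomputed. The pivot ends when the target is reached. The program is *nondegenerate* if, for every stationary $B$, only the members of $B$ are tight at $x_B$.

Gärtner [5] gave a randomized subexponential algorithm for problems of this kind. I know of no earlier quasi-polynomial bound even for the shortest sequence of active-set pivots.

**Theorem 2.** *For nondegenerate rational programs with a strictly concave quadratic objective, there is a deterministic rule, computable in polynomial time per pivot, with which the primal active-set method reaches the optimum from any stationary set in at most $2n^{\log d+1}$ pivots.*

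*Proof.* Let $i\in B$ be improving, and put $p=x_{B\setminus\{i\}}-x_B$. Since $y_i\ne0$, we have $p\neq0$, and concavity gives $0<\nabla\varphi(x_B)p=y_ia_ip$. Thus $a_ip<0$. By nondegeneracy the first move has positive length, so it increases $\varphi$. Later moves do not decrease $\varphi$.

The normal of a blocking constraint is not orthogonal to the direction of motion, while the normals already in the set are. Hence the normals stay independent, and the pivot ends at a stationary set after at most $d$ additions. This proves (A).

Under the hypothesis of (B), every $x\in F_I$ satisfies
$$\varphi(x)\le\varphi(x_B)+\sum_{i\in B} y_i(a_ix-b_i)\le\varphi(x_B).$$
This proves (B).

On a one-dimensional face, one pivot reaches the optimum. The numbers $v_I(j)$, now defined with $\varphi$, can be computed in polynomial time [12]. The procedure Walk and its analysis use nothing else. ∎

We return to linear programs and dispense with the solver. Call a linear program *generic* if the constraints tight at any point have independent normals and no multiplier $y_i$ of a feasible basis is zero. Symbolic perturbation of $b$ and $c$ makes any program generic.

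The next rule is the Random-Facet rule of [8, 14] with its random choices written down in advance. That rule draws far more than polynomially many random numbers, so we first show that they can be reused. We then fix them by Adleman's argument [1].

**Theorem 3.** *For all $n>d$ there is a table of polynomial size with the following property. Using the table, a deterministic polynomial-time rule solves every generic real linear program with $d$ variables and $n$ constraints, from every feasible basis, in*
$$n^{O(1)}\exp\!\big(O(\sqrt{(n-d)\log n}\,)\big)$$
*pivots. The rule sees only the current basis and which of its members are improving.*

*Proof.* An *array* consists of numbers $r_{e,t}\in\{1,\dots,e\}$ for $1\le e\le d$ and $1\le t\le n$. Given an array and a set $I\subseteq B$, put $e=d-|I|$. The procedure $\mathrm{Run}(I)$ performs the following round for $t=1,2,\dots$.

> If no member of $B\setminus I$ is improving, return. Otherwise let $j$ be the $r_{e,t}$-th smallest member of $B\setminus I$, and call $\mathrm{Run}(I\cup\{j\})$. Then release $j$ if it is improving.

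By (A) and (B), a constraint released at the end of a round does not enter the basis again during the call. So $t\le n$ whenever the array is consulted.

If the objective is unbounded on $F_{I\cup\{j\}}$, the inner call finds a ray and everything stops. Otherwise it ends at the optimum of that face, which is unique by genericity. Hence the basis at the start of round $t+1$ is determined by the basis at the start of round $t$ and by $r_{e,t}$. It does not depend on the rows of the array below $e$. This is what allows all inner calls to share those rows.

Call $j\notin I$ *live* if $j\in B$ or $v_I(j)>cx_B$. The live set can only shrink during a call. Choose the entries of the array independently and uniformly. Let $g(e,k)-1$ be the supremum of the expected number of remaining pivots in a call, taken from the start of a round at a fixed basis with at most $e+k$ live constraints.

The inner call has at most $e-1+k$ live constraints. Order the $e$ members of $B\setminus I$ by increasing $v_I$. The position $i$ of $j$ in this order is uniform. If the round ends with a pivot, the first $i$ of these constraints are no longer live. At least $e$ constraints must still be live, so $i\le k$. The new basis depends only on $r_{e,t}$, so the entries used from then on are uniform conditionally on it. Linearity of expectation gives
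$$g(e,k)\le g(e-1,k)+\frac1e\sum_{i=1}^{\min(e,k)}g(e,k-i).\tag{3}$$
Also $g(e,k)\le n^e$, since no basis is visited twice.

Fix $\theta>0$. Put $A_e=n^{2/\theta}$ for $e\le2/\theta$, and $A_e=A_{e-1}/(1-\frac1{e\theta})$ for larger $e$. Since $\sum_{i\ge1}(1+\theta)^{-i}=1/\theta$, induction on $e$ and $k$ in (3) gives $g(e,k)\le A_e(1+\theta)^k$. Using $1/(1-u)\le\exp(2u)$ for $0\le u\le\frac12$, we obtain
$$g(d,n-d)\le\exp\!\Big(\theta(n-d)+\frac2\theta(\ln n+\ln d+1)\Big).$$
With $\theta=\sqrt{(\ln n)/(n-d)}$, the right side is at most an integer $T=\exp(O(\sqrt{(n-d)\log n}\,))$.

The table consists of $T$ and of $K$ independent random arrays. The rule tries the arrays in turn. With each one it calls $\mathrm{Run}(\emptyset)$ from the current basis, and gives up if the program is not solved after $2T$ pivots. Each attempt starts at a basis that is independent of its own array. By Markov's inequality it fails with conditional probability at most $\frac12$. So for a fixed program and initial basis, all attempts fail with probability at most $2^{-K}$.

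Consider the matrix with rows $(a_i,b_i)$, $(c,0)$ and $(0,1)$. By Cramer's rule, the signs of its maximal minors determine the feasible bases and their improving members. They also determine the outcome of each pivot, which is the unique other feasible basis containing $B\setminus\{j\}$ if there is one, and a ray otherwise. So they determine the whole course of the rule.

By the theorem of Warren [17], in the form given by Pollack and Roy [15], $s$ real polynomials of degree at most $D$ in $u$ variables have at most $(CDs)^u$ sign patterns, where $C$ is an absolute constant. Here $s=\binom{n+2}{d+1}$, $D=d+1$ and $u\le(n+1)(d+1)$. Including the choice of the initial basis, there are $2^{O(nd^2\log n)}$ cases.

For a suitable $K=O(nd^2\log n)$, a random table therefore succeeds in all cases at once with probability at least $1-2^{-n}$. Fix such a table. It has $Kdn+1$ entries of polynomial length. As in Theorem 1, only polynomially many calls are opened between two pivots. The rule makes at most $2KT$ pivots, which is the stated bound. ∎
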